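\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\ov}{\overline}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Cores}{\operatorname{Cores}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Nm}{\operatorname{N}}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\newtheorem{exs}[theo]{Examples}

\begin{document}

\title{Locally trivial torsors with a zero-cycle of degree one}
\author{Claude}
\date{Autonomous unpublished manuscript}

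\begin{abstract}
Let $K=k((t))(u)$ or $K=k((X,Y))$. It is known that a torsor under a connected linear $K$-group can have points at all discrete valuations of $K$ and no $K$-point. We show that this can happen even when the torsor has a zero-cycle of degree one. For a suitable field $k$ of characteristic zero, which can be taken of cohomological dimension $2$, we construct a non-trivial torsor under a semisimple $K$-group which is trivial at every discrete valuation, over a quadratic extension, and over a cubic extension. No invariant with corestriction maps detects this failure of the local-global principle, and no locally constant cohomology class, of any degree, obstructs it.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The setting}\label{setting}

Let $k$ be a field of characteristic zero and $R$ a complete noetherian local domain which contains $k$ and has residue field $k$. Let $\cX$ be a regular integral scheme of dimension $2$, projective and surjective over $R$. As in \cite{CTPS}, there are two cases.

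(a) The \emph{semi-global} case: $R=k[[t]]$ and $\cX$ is a model of a curve over $k((t))$.

(b) The \emph{local} case: $R$ has dimension $2$ and $\cX$ is a resolution of its singularities.

Let $K$ be the function field of $\cX$ and $\Omega$ the set of all its discrete valuations of rank one. For $v\in\Omega$, let $K_v$ be the henselization. Consider a torsor $E$ under a connected linear $K$-group $G$. Here are two necessary conditions for $E$ to have a $K$-point.

\smallskip
(L) $E(K_v)\neq\emptyset$ for every $v\in\Omega$.

(Z) $E$ has a zero-cycle of degree one.
\smallskip

Over a number field, Sansuc \cite{Sa} proved that the torsors satisfying (L) form a finite abelian group, and that the failure of the Hasse principle for $E$ is measured by the locally constant classes in its Brauer group. He also proved that (Z) implies the existence of a rational point.

Over the fields $K$ above, Harbater, Hartmann and Krashen \cite{HHK1,HHK2} obtained local-global principles for $K$-rational groups. For groups with good reduction, see the recent paper \cite{BS}. Colliot-Th\'el\`ene, Parimala and Suresh \cite{CTPS} showed that (L) is not sufficient in general. Their examples come from a loop in the special fibre and are explained by a reciprocity law. They end by comparing their results with Sansuc's theorem, and ask how far the analogy extends.

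For tori, theorems of Sansuc's kind have since been proved by duality when the residue field is finite or algebraically closed \cite{HS,CTH,Iz}. For homogeneous spaces, see \cite{GL}. For a general residue field, Colliot-Th\'el\`ene, Harbater, Hartmann, Krashen, Parimala and Suresh \cite{CHHKPS1,CHHKPS2} relate the failure of the local-global principle to $R$-equivalence, and give further counterexamples. The counterexamples in the literature known to us are all detected in an abelian group with corestriction maps, such as the cohomology of a torus or of a finite module, or a group $SK_1$. Such examples cannot satisfy (Z).

Whether (Z) alone suffices, over an arbitrary field, is a question of Serre \cite{Se2}. Positive answers for many classical groups are in \cite{BL,Bl,Bh}. Florence \cite{Fl} and Parimala \cite{Pa} gave counterexamples for homogeneous spaces which are not torsors.

\medskip
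\emph{Any description of the locally trivial torsors by duality or by abelian cohomology would imply that {\rm (L)} and {\rm (Z)} together force $E(K)\neq\emptyset$. Is this weak form of Sansuc's theorem true?}

\subsection{Results}

The answer is no, in both the semi-global and the local case.

\begin{theo}\label{main}
There exist a field $k$ containing $\C$ and extensions $k_2/k$ and $k_3/k$, of degrees $2$ and $3$, with the following property. For $K=k((t))(u)$ and for $K=k((X,Y))$, there exist a connected semisimple $K$-group $G$ and a $G$-torsor $E$ such that:

{\rm (i)} $E(K_v)\neq\emptyset$ for every discrete valuation $v$ of $K$;

{\rm (ii)} $E(K\otimes_k k_2)\neq\emptyset$ and $E(K\otimes_k k_3)\neq\emptyset$;

{\rm (iii)} $E(K)=\emptyset$.

\noindent
One may take $k$ finitely generated over $\C$. One may instead take $k$ of cohomological dimension $2$.
\end{theo}

It follows that no invariant with corestriction maps detects $E$. It also follows that the reciprocity obstruction of \cite{CTPS} vanishes on every locally constant class, in every degree and on every model (Corollary \ref{obstruction}).

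If one forgets (i), the theorem gives a negative answer to Serre's question. The group of \S\ref{D4} also violates the norm principle, which holds for $R$-trivial elements \cite{Gi,Me} and for groups with no factor of type $D_n$ ($n\geq4$), $E_6$ or $E_7$ \cite{BM}. We claim no priority for these two by-products, which are proved here in full. \emph{The point of the theorem is that {\rm (i)} and {\rm (ii)} hold together.}

The proof has three steps. In \S\ref{torus} we construct $k$, a quadratic extension $k_2=k(\sqrt f)$, a $k$-torus $T$ of rank $4$, and a non-zero class in $H^1(k,T)$ attached to $f$. Its non-vanishing comes from a parity argument at the fixed points of an involution.

In \S\ref{D4} we embed $T$ in a group $H$ of type $D_4$ over $k(x,y)$. The class attached to $f$ lifts to the centre of $H$. The lifted class is the corestriction of a class which comes from a point of the adjoint group over $k_2(x,y)$. It does not itself come from a point over $k((x))((y))$. This obstruction is read off at a valuation, so on its own it is incompatible with (i).

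In \S\ref{loop} we use a loop in the special fibre to hide it. We construct a finite group through which the class of $f$ lifts at every valuation, while the classes which lift globally have trivial image in $H^1(k,T)$. The pieces are assembled in \S\ref{assembly}.

Several tools are borrowed. The triangle in the special fibre and the final Weil restriction are from \cite{CTPS}. The passage from tori to semisimple groups is Serre's method \cite[III, \S4.7]{Se1}, used there in the same way. Carrying an $R$-equivalence class of a norm one torus around a loop is an idea of \cite{CHHKPS1}. The group $H$ is a loop group in the sense of Gille and Pianzola \cite{GP}, and Lemma \ref{bounded} is a standard fact of Bruhat--Tits theory.

\medskip
From now on all fields contain $\C$. If $Z$ is a constant group killed by $2$, we write $H^1(F,Z)=Z\otimes F^\times$ additively. Thus $\Cores(z\otimes b)=z\otimes\Nm(b)$. If $\lambda$ is an $F$-point of order $2$ of an algebraic group and $b\in F^\times$, then $\lambda^{(b)}$ denotes the cocycle which takes the value $\lambda$ on the automorphisms moving $\sqrt b$, and $1$ on the others. For a semisimple simply connected group $H$ with centre $Z$, we put $\ov H=H/Z$ and write
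$$\partial_H:\ov H(F)\to H^1(F,Z)$$
for the connecting homomorphism.

\section{A torus of rank four}\label{torus}

\subsection{Quaternions and the root system $D_4$}

Consider Hamilton's quaternions, with basis $1,i,j,ij$. Let $\cO$ be the Hurwitz order. Let $N\subset\cO$ be the lattice of quaternions with integer coordinates of even sum. It is a two-sided ideal, with $N=\cO(1-i)$ and $N^2=2\cO$.

The lattices $N$ and $\cO$ are the coroot and coweight lattices of $D_4$. The Weyl group $W$ consists of the signed permutations of the basis with an even number of sign changes. It contains the group $\Gamma$ of left multiplications by $\pm1,\pm i,\pm j,\pm ij$. It also contains the right multiplication $a$ by $i$, which commutes with $\Gamma$.

\begin{lem}\label{lattice}
{\rm (i)} Every non-trivial subgroup of $\Gamma$ contains $-1$.

{\rm (ii)} $(1+i+j+ij)N\subset 2N$.

{\rm (iii)} The map $1-a$ sends $\cO$ onto $N$ and $\frac12N$ onto $\cO$.

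{\rm (iv)} Both $\Gamma$ and $a$ act trivially on $\frac12N/\cO$.

{\rm (v)} An element of $W$ which acts trivially on $N/2N$ is $\pm1$.
\end{lem}

\begin{proof}
Statement (i) is clear, and (ii) holds because $(1+i+j+ij)/2\in\cO$. Statements (iii) and (iv) follow from $N=\cO(1-i)$ and $N^2=2\cO$, since $i-1$ and $j-1$ lie in $N$. Two coroots which are congruent modulo $2N$ are equal or opposite, since the squared length of their difference is divisible by $8$. So an element as in (v) acts on each coroot by a sign. The sign is constant because the root system is irreducible.
\end{proof}

Let $T_s$ be a maximal torus of $\mathrm{Spin}_8$ over $\C$, with cocharacter lattice $N$. Let $Z=\cO/N\simeq(\Z/2)^2$ be the centre. Put $\ov T_s=T_s/Z$ and
$$\Lambda=T_s[2]/Z=\tfrac12N/\cO\subset\ov T_s.$$
By Lemma \ref{lattice}, the map $1-a$ induces a $\Gamma$-equivariant \emph{isomorphism}
$$\theta:\ov T_s\to T_s,\qquad\text{with }\theta(\Lambda)=Z.$$
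Fix an element $n$ of the adjoint group which normalizes $\ov T_s$ and induces $a$. For two elements $g,h$ of the adjoint group, let $[g,h]$ be the commutator of their lifts to $\mathrm{Spin}_8$. Then $\theta(s)=[s,n]$ for $s\in\ov T_s$.

Let $\widehat\Gamma$ be the group of elements of the normalizer of $\ov T_s$ which commute with $n$ and whose image in $W$ lies in $\Gamma$. Since $1-a$ is surjective on $\ov T_s$, all the lifts of $a$ are conjugate under $\ov T_s$. So $\widehat\Gamma\to\Gamma$ is onto. Its kernel is $\theta^{-1}(Z)=\Lambda$. Both $\widehat\Gamma$ and $n$ centralize $\Lambda$.

Choose a Galois extension with group $\widehat\Gamma$ of a field $k_0$ finitely generated over $\C$. Let $l_0/k_0$ be its subextension with group $\Gamma$. Twisting by $\widehat\Gamma$ gives an inner $k_0$-form $H_0$ of $\mathrm{Spin}_8$, with a maximal torus $T$ split by $l_0$. By construction,
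$$n\in\ov H_0(k_0),\qquad \Lambda\subset\ov T(k_0),$$
and $\theta:\ov T\to T$ is an isomorphism over $k_0$.

\subsection{The field $k$}

Fix $z\in Z$ with $z\neq1$. Let $k_2=k_0(T)$ be the function field of $T$. Let $\sigma$ be its automorphism induced by the involution $s\mapsto zs^{-1}$ of $T$. Let $k$ be the fixed field of $\sigma$, and write $k_2=k(\sqrt f)$.

\begin{prop}\label{parity}
The image of $z\otimes f\in H^1(k,Z)$ in $H^1(k,T)$ is not zero.
\end{prop}

\begin{proof}
Suppose it is zero. Then there is $h\in T(k_2)$ with $\sigma(h)=zh$. We view $h$ as a $\Gamma$-invariant element of $N\otimes l_0(T_s)^\times$, where $\Gamma$ acts on $N$, on $l_0$ and on $T_s$.

The fixed points of $\sigma$ are the points $p\in T_s(\C)$ with $p^2=z$. They are permuted by $\Gamma$, and $-1\in\Gamma$ sends $p$ to $p^{-1}$. Let $m_p$ denote the multiplicity at $p$ of a divisor or of a rational function on $T_{s,l_0}$. The involution $\sigma$ acts by $-1$ on the tangent space at $p$. Let $g$ be a non-zero rational function with $\sigma(g)=eg$, where $e$ is invertible at $p$. Comparing initial forms at $p$ gives
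\begin{equation}\label{sign}
(-1)^{m_p(g)}=e(p).
\end{equation}
Apply this to $g=\chi(h)$, for a character $\chi$ with $\chi(z)=-1$. We find
\begin{equation}\label{odd}
m_p(h)\notin 2N.
\end{equation}

Now let $D$ be a $\sigma$-invariant divisor on $T_{s,l_0}$. It is the divisor of a function $g$. The quotient $\sigma(g)/g$ is a unit on the torus, so it is the product of a constant and a character $\chi$. By \eqref{sign},
$$(-1)^{m_p(D)-m_{p^{-1}}(D)}=\chi(p^2)=\chi(z).$$
Hence the class $\varepsilon(D)$ of $m_p(D)-m_{p^{-1}}(D)$ modulo $2$ does not depend on the fixed point $p$.

The group $\Div^\sigma$ of $\sigma$-invariant divisors has a basis permuted by $\Gamma$, and $\dv(h)$ lies in $(N\otimes\Div^\sigma)^\Gamma$. By Lemma \ref{lattice} (i), a basis element with non-trivial stabilizer has coefficient $0$ in $\dv(h)$. So $\dv(h)$ is a finite sum of terms $\sum_{\gamma\in\Gamma}\gamma v\otimes\gamma D$, with $v\in N$ and $D\in\Div^\sigma$. Group $\gamma$ with $-\gamma$. The multiplicity at $p$ of such a term is then
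$$\sum_{\gamma\in\{1,i,j,ij\}}\bigl(m_{\gamma^{-1}p}(D)-m_{(\gamma^{-1}p)^{-1}}(D)\bigr)\,\gamma v\ \equiv\ \varepsilon(D)\,(1+i+j+ij)v \pmod{2N}.$$
By Lemma \ref{lattice} (ii) it lies in $2N$. This contradicts \eqref{odd}.
\end{proof}

The rest of the paper uses only the following properties of $k$.

\begin{prop}\label{data}
{\rm (i)} The algebra $l=l_0\otimes_{k_0}k_2$ is a field, Galois of degree $16$ over $k$. It splits $T$. The torus $T$ is anisotropic over every extension of $k$ of odd degree.

{\rm (ii)} There is $s\in T(k_2)$ with $s\,\sigma(s)=z$.

{\rm (iii)} The image of $z\otimes f$ in $H^1(k,T)$ is not zero.

{\rm (iv)} There is a cubic extension $k_3/k$ with $k_3\otimes_kk_3\simeq k_3\times k_3(\sqrt f)$.

Moreover, $k$ has a regular extension of cohomological dimension $2$ over which {\rm (i)--(iv)} still hold.
\end{prop}

\begin{proof}
Statement (i) holds because $k_2$ is regular over $k_0$ and $-1\in\Gamma$. For (ii), take the generic point of $T$. Statement (iii) is Proposition \ref{parity}.

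For (iv), choose a discrete valuation of $k_2$ not fixed by $\sigma$. Choose $b\in k_2$ of value $1$ at this valuation and $0$ at its conjugate. Then $\rho=b/\sigma(b)$ is not a cube, and $\sigma(\rho)=\rho^{-1}$. So $k_2(\sqrt[3]\rho)$ is Galois over $k$ with group $S_3$. Let $k_3$ be a cubic subfield.

For the last statement we use a tower of function fields, by a method which goes back to Merkurjev (compare \cite{Du}). Let $V$ be a torsor under a semisimple simply connected group over a field $F\supset k$. Over $\ov F$ it has only constant units and has trivial Picard group. The quotient $\ov F(V)^\times/\ov F^\times$ is therefore a permutation module. By Hilbert's theorem 90, the inclusion $\ov F^\times\subset\ov F(V)^\times$ has an equivariant retraction. So $H^1(F,T)\to H^1(F(V),T)$ is injective.

Let $F^+$ be the union of the function fields of all finite products of torsors under groups $R_{F'/F}\mathrm{SL}_1(A)$, with $F'/F$ finite and $A$ central simple over $F'$. Iterate $F\mapsto F^+$ countably many times, starting from $k$. The union $\tilde k$ is regular over $k$, so it satisfies (i), (ii) and (iv). It satisfies (iii) by the injectivity just proved. Over every finite extension of $\tilde k$, every reduced norm map is onto. By the Merkurjev--Suslin theorem \cite[\S24]{Su}, this means that $\operatorname{cd}\tilde k\le2$. By (iii), equality holds.
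\end{proof}

\emph{From now on $k$ denotes either of the two fields of Proposition \ref{data}.}

\section{A group of type $D_4$}\label{D4}

\subsection{Construction}

We use one elementary formula. Let $H'$ be an inner form of $\mathrm{Spin}_8$ over a field $F$. Let $\lambda\in\ov{H'}(F)$ have order $2$, and let $H''$ be the twist of $H'$ by $\lambda^{(b)}$. If $g\in\ov{H'}(F)$ commutes with $\lambda$, then $g$ is also an $F$-point of $\ov{H''}$, and
\begin{equation}\label{twist}
\partial_{H''}(g)=\partial_{H'}(g)+[\lambda,g]\otimes b.
\end{equation}
This follows by applying the twisted Galois action to a lift of $g$.

Put $\lambda_1=\theta^{-1}(z)$, and choose $\lambda_2$ so that $\lambda_1,\lambda_2$ generate $\Lambda$. With $s$ as in Proposition \ref{data} (ii), put $r=\theta^{-1}(s)\in\ov T(k_2)$. Then $r\,\sigma(r)=\lambda_1$.

Let $\tau$ generate the Galois group of the cyclic quartic extension $k(\sqrt[4]f)/k$. There is a cocycle $\zeta$ with values in $\ov T$ such that $\zeta_\tau=r$. It satisfies $\zeta_{\tau^2}=\lambda_1$, so its restriction to $k_2$ is $\lambda_1^{(\sqrt f)}$. Since $r^2=\lambda_1\,r\,\tau(r)^{-1}$, the cocycle $\zeta^2$ is cohomologous to $\lambda_1^{(f)}$. Applying $\theta$ and Proposition \ref{data} (iii), we see that
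\begin{equation}\label{twozeta}
\text{the class of $\zeta^2$ in $H^1(k,\ov T)$ has order exactly $2$.}
\end{equation}

Let $H_1$ be the $k$-group obtained by twisting $H_0$ by $\zeta$. It contains $T$, and $\Lambda\subset\ov H_1(k)$. Let $x,y$ be two variables. \emph{We define $H$ to be the twist of $H_1$ over $k(x,y)$ by $\lambda_1^{(x)}\lambda_2^{(y)}$.}

\begin{prop}\label{norm}
Let $F$ be an extension of $k(x,y)$ in which $f$ is not a square. Then $n\in\ov H(F(\sqrt f))$, and
$$\Cores_{F(\sqrt f)/F}\,\partial_H(n)=z\otimes f.$$
\end{prop}

\begin{proof}
Over $F(\sqrt f)$, the group $H$ is the twist of $H_0$ by $\lambda_1^{(\sqrt f)}\lambda_1^{(x)}\lambda_2^{(y)}$. We have $[\lambda_1,n]=\theta(\lambda_1)=z$. So \eqref{twist} gives
$$\partial_H(n)=z\otimes\sqrt f+\bigl(\partial_{H_0}(n)+z\otimes x+[\lambda_2,n]\otimes y\bigr).$$
The term in parentheses comes from $H^1(F,Z)$, so its corestriction is zero. The corestriction of the first term is $z\otimes(-f)=z\otimes f$.
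\end{proof}

\subsection{Local computations}

\begin{lem}\label{bounded}
Let $L$ be a linear algebraic group over a field $F$, with reductive identity component. Let $\lambda\in L(F)$ have order $2$. Assume that $\lambda$ centralizes no non-trivial $F$-homomorphism $\Gm\to L$. Let $\iota$ be the automorphism $\varpi\mapsto-\varpi$ of $F((\varpi))$. Then every $g\in L(F((\varpi)))$ with $g=\lambda\,\iota(g)\,\lambda^{-1}$ lies in $L(F[[\varpi]])$.
\end{lem}

\begin{proof}
Embed $L$ as a closed subgroup of some $\mathrm{GL}(V)$. For $m\in\Z$, let $V_m\subset V$ be the reduction of $V[[\varpi]]\cap\varpi^{-m}gV[[\varpi]]$. The map $\lambda\iota$ preserves both lattices. So the filtration $(V_m)$ is stable under $\lambda$.

The Cartan decomposition over $\ov F$ gives $g=h_1\mu(\varpi)h_2$, with $h_1,h_2\in L(\ov F[[\varpi]])$ and $\mu$ a cocharacter. Put $\mu'=h_1(0)\mu h_1(0)^{-1}$. Then $V_m\otimes\ov F$ is the sum of the weight spaces of $\mu'$ of weight at most $m$. The stabilizer of the filtration in $L^\circ$ is therefore a parabolic $F$-subgroup $P$. Let $U$ be its unipotent radical.

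The cocharacters of $L_{\ov F}$ which define this filtration form a principal homogeneous space under $U(\ov F)$. Indeed, such a cocharacter lies in $P$. After conjugation by $U$ it commutes with $\mu'$, and then it equals $\mu'$. The centralizer of $\mu'$ in $U$ is trivial.

The group $\Gal(\ov F/F)\times\langle\lambda\rangle$ acts on this space. It has a fixed point, because $U(\ov F)$ has a characteristic filtration whose quotients are $\Q$-vector spaces. By hypothesis the fixed cocharacter is trivial. Hence $\mu$ is trivial.
\end{proof}

For a finite extension $k'$ of $k$, we have
\begin{equation}\label{dec}
H^1\bigl(k'((x))((y)),Z\bigr)=H^1(k',Z)\oplus(Z\otimes x)\oplus(Z\otimes y).
\end{equation}

\begin{prop}\label{local}
Let $g\in\ov H\bigl(k_3((x))((y))\bigr)$. Write
$$\partial_H(g)=e+z_1\otimes x+z_2\otimes y,\qquad e\in H^1(k_3,Z),\quad z_1,z_2\in Z.$$
If $z_1=z_2=1$, then the image of $e$ in $H^1(k_3,T)$ is zero.
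\end{prop}

\begin{proof}
Let $M$ be the centralizer of $\Lambda$ in $\ov H_1$. Each root takes the value $1$ on some coroot, so no root is trivial on $T[2]$. The identity component of $M$ is therefore $\ov T$, which is anisotropic over $k_3$.

We apply Lemma \ref{bounded} twice. First take $F=k_3$, $\varpi=\sqrt x$, $\lambda=\lambda_1$, and let $L$ be the centralizer of $\lambda_2$ in $\ov H_1$. Let $L'$ be the twist of $L$ by $\lambda_1^{(x)}$. We find that $L'(k_3((x)))$ is contained in $L(k_3[[\sqrt x]])$. In particular it is bounded, so $L'$ has no non-trivial cocharacter over $k_3((x))$. Next take $F=k_3((x))$, $\varpi=\sqrt y$, $\lambda=\lambda_2$, and the twist of $\ov H_1$ by $\lambda_1^{(x)}$. The centralizer of $\lambda_2$ in this group is $L'$, so the lemma applies again.

Let $A$ be the henselian valuation ring of rank two of $k_3((\sqrt x))((\sqrt y))$. The two steps show that $g$ lies in $\ov H_1(A)$. Its reduction $g_0$ commutes with $\lambda_1$ and $\lambda_2$, so $g_0\in M(k_3)$. We may view $g_0$ as a point of $\ov H$.

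By Hensel's lemma, $g_0^{-1}g$ has a unique lift to $H_1(A)$ which reduces to $1$. By uniqueness, this lift is fixed by the twisted Galois action. Hence $\partial_H(g)=\partial_H(g_0)$. Formula \eqref{twist} now gives
$$e=\partial_{H_1}(g_0),\qquad z_1=[\lambda_1,g_0],\qquad z_2=[\lambda_2,g_0].$$

Assume $z_1=z_2=1$. Then $g_0$ acts trivially on $T[2]\simeq N/2N$. By Lemma \ref{lattice} (v), its image in the Weyl group is $\pm1$.

The points of the component of $M$ above $-1$ are the elements $q\,n^2$ with $q\in\ov T$. A Galois automorphism $\gamma$ sends $q\,n^2$ to
$$\zeta_\gamma\,\gamma(q)\,n^2\,\zeta_\gamma^{-1}=\zeta_\gamma^2\,\gamma(q)\,n^2.$$
So this component has a $k_3$-point only if $\zeta^2$ is a coboundary over $k_3$. That is excluded by \eqref{twozeta}, since $[k_3:k]$ is odd.

Thus $g_0\in\ov T(k_3)$. Its coboundary $e$ then dies in $H^1(k_3,T)$.
\end{proof}

\section{A loop in the special fibre}\label{loop}

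\subsection{The double cover}

Let $\cX$ and $K$ be as in \S\ref{setting}, with residue field $k$. In this section and in \S\ref{group} we assume:

\smallskip
\emph{The reduced special fibre of $\cX$ is $k$-isomorphic to the triangle $X_1X_2X_3=0$ in $\PP^2_k$.}

\begin{exs}\label{examples}
(a) Take $R=k[[t]]$, and let $\cX\subset\PP^2_R$ be given by
$$X_1X_2X_3=t(X_1^3+X_2^3+X_3^3).$$
Then $K$ is a finite extension of $k((t))(u)$.

(b) Take $R=k[[X_1,X_2,X_3]]/(X_1X_2X_3+X_1^4+X_2^4+X_3^4)$, the singularity due to Gabber which is used in \cite{CTPS}. Let $\cX$ be the blow-up of the closed point. In one chart it has equation $Y_2Y_3+X_1(1+Y_2^4+Y_3^4)=0$. Then $K$ is a finite extension of $k((X_1,X_2))$.

In both cases the Jacobian criterion shows that $\cX$ is regular along the special fibre, hence everywhere.
\end{exs}

The triangle has a connected \'etale double cover by a hexagon of projective lines, which is split over each side. As $R$ is complete, it lifts to a connected \'etale double cover $\cX'\to\cX$ \cite[X, 2.1]{SGA1}. Let $K'$ be the function field of $\cX'$.

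\begin{lem}\label{split}
The extension $K'/K$ splits over $K_v$ for every $v\in\Omega$.
\end{lem}

\begin{proof}
Let $\mathfrak m$ be the maximal ideal of $R$. The group $1+\mathfrak m$ is divisible, so $v$ vanishes on it. Suppose that $b\in R$ has $v(b)<0$. For $0\neq\pi\in\mathfrak m$ and $m$ large, we would have $v(1+\pi b^m)<0$. So $v$ is non-negative on $R$. By properness it has a centre $\xi$ on $\cX$, which is not the generic point.

It is enough to show that the cover splits over the residue field of $\xi$. This is clear if $\xi$ lies in the special fibre. Otherwise the closure of $\xi$ is finite over $R$, so it is the spectrum of a complete local ring. The cover splits at its closed point, hence over the whole closure.
\end{proof}

Fix a $k$-point $P$ of the special fibre, and regular parameters $x,y\in K$ at $P$. The complete local ring at $P$ is $k[[x,y]]$. This gives inclusions
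$$k(x,y)\subset K\subset\widehat K:=k((x))((y)).$$

\subsection{A class which lifts locally}

Let $S=R^1_{l/k}\Gm$ and $S_2=R^1_{k_2/k}\Gm$ be the norm one tori. For a field $F\supset k$, let
$$\psi:S(F)\to F^\times/F^{\times2}$$
be the composite of $\Nm_{l/k_2}:S\to S_2$ with the connecting map of the squaring isogeny of $S_2$. Explicitly, if $\Nm_{l/k_2}(w)=\sigma(b)/b$, then $\psi(w)=b\,\sigma(b)$. For a field $F\supset K$, put
$$\Psi(F)=\psi\bigl(\Nm_{K'/K}\,S(K'\otimes_KF)\bigr)\subset F^\times/F^{\times2}.$$

\begin{prop}\label{hide}
{\rm (i)} For every $v\in\Omega$, we have $f\in\Psi(K_v)$.

{\rm (ii)} The image in $\widehat K^\times/\widehat K^{\times2}$ of any element of $\Psi(K)$ is the class of an element of $\Nm_{l/k}(l^\times)$.
\end{prop}

\begin{proof}
(i) Let $\omega\in\C$ be a primitive $16$-th root of unity. It lies in $S(k)$, and
$$\Nm_{l/k_2}(\omega)=\omega^8=-1=\sigma(\sqrt f)/\sqrt f.$$
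So $\psi(\omega)$ is the class of $-f$, which is that of $f$. By Lemma \ref{split}, the norm $S(K'\otimes_KK_v)\to S(K_v)$ is onto.

(ii) Let $\Delta=\Gal(l/k)$. Consider the exact sequence of $k$-tori
$$1\to S_1\to (R_{l/k}\Gm)^{\Delta}\to S\to1,\qquad (b_\delta)_{\delta\in\Delta}\mapsto\prod_\delta\delta(b_\delta)/b_\delta,$$
in which the middle term is a product of copies indexed by $\Delta$. The torus $S_1$ is flasque \cite{CTS1}. Indeed, let $I\subset\Z[\Delta]$ be the augmentation ideal and $\Delta'\subset\Delta$ a subgroup. The first cohomology group of $\Delta'$ in the cocharacter lattice of $S_1$ is $\widehat H^0(\Delta',I)=\widehat H^{-1}(\Delta',\Z)=0$.

Let $w\in S(K')$. On a regular integral scheme, every torsor under a flasque torus over the function field extends to the scheme \cite[Theorem 2.2]{CTS2}. So the coboundary of $w$ is the restriction of a class $\beta\in H^1(\cX',S_1)$.

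Let $P_1,P_2\in\cX'(k)$ be the two points above $P$. They are joined in the hexagon by a chain of projective lines which meet in $k$-points. The map $H^1(k,S_1)\to H^1({\mathbf A}^1_k,S_1)$ is bijective. So $\beta$ takes the same value at all the $k$-points of each line, and $\beta(P_1)=\beta(P_2)$.

The points $P_1,P_2$ define the two $K$-embeddings of $K'$ in $\widehat K$. Let $w_1,w_2\in S(\widehat K)$ be the images of $w$. Over the complete local ring at $P_m$, the class $\beta$ is the constant class $\beta(P_m)$. Hence $w_1$ and $w_2$ have the same coboundary. So $w_1/w_2$ is a product of elements $\delta(b)/b$, with $b\in(l\otimes_k\widehat K)^\times$.

The value of $\psi$ on $\delta(b)/b$ is $1$ if $\delta$ fixes $k_2$, and $\Nm_{l/k}(b)$ otherwise. Therefore
$$\psi(\Nm_{K'/K}w)=\psi(w_1w_2)=\psi(w_1/w_2)$$
is the class of a norm from $l\otimes_k\widehat K=l((x))((y))$. Modulo squares, the multiplicative group of this field is generated by $l^\times$, $x$ and $y$. The norms of $x$ and $y$ are squares, which gives (ii).
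\end{proof}

\begin{lem}\label{finite}
There exist a finite commutative $K$-group $B$, killed by $64$, and a homomorphism $\pi:B\to\mu_2$ with the following property. For every field $F\supset K$, the image of $H^1(F,B)\to H^1(F,\mu_2)$ is $\Psi(F)$.
\end{lem}

\begin{proof}
Pull back the squaring isogeny of $S_2$ along the composite of norms $R_{K'/K}S\to S\to S_2$. This gives an extension
$$1\to\mu_2\to\widetilde S\to R_{K'/K}S\to1,$$
and $\Psi(F)$ is the kernel of $H^1(F,\mu_2)\to H^1(F,\widetilde S)$. Both norms are surjective on cocharacters, so $\widetilde S$ is a torus. It is split by $K'l$. Hence $H^1(F,\widetilde S)$ is killed by $32$, and it injects into $H^2(F,\widetilde S[32])$.

Let $B$ be the group of $b\in\widetilde S$ with $b^{32}\in\mu_2$, and put $\pi(b)=b^{32}$. A class of $H^1(F,\mu_2)$ lifts to $H^1(F,B)$ exactly when its coboundary in $H^2(F,\widetilde S[32])$ vanishes. This coboundary is the composite
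$$H^1(F,\mu_2)\to H^1(F,\widetilde S)\hookrightarrow H^2(F,\widetilde S[32]).\qedhere$$
\end{proof}

\section{The counterexample}\label{assembly}

\subsection{The group and the torsor}\label{group}

We view $H$ as a $K$-group through $k(x,y)\subset K$. Put $K_2=K\otimes_kk_2$ and $K_3=K\otimes_kk_3$. These are fields, since $K\subset\widehat K$.

The character group of $B$ is a quotient of a permutation $\Z/64$-module. So there is an \'etale $K$-algebra $A$ such that $B$ embeds in the centre of $J=R_{A/K}\mathrm{SL}_{64}$. Put
$$\widetilde G=R_{K_3/K}H\times J,\qquad C=R_{K_3/K}Z\times B.$$
Then $C$ is a central subgroup of the semisimple simply connected group $\widetilde G$. Identify $\mu_2$ with $\{1,z\}\subset Z$, and consider the surjection
$$\nu:C\to Z,\qquad (c,b)\mapsto\Nm_{K_3/K}(c)\,\pi(b).$$

\emph{Let $G=\widetilde G/\ker\nu$. It is a connected semisimple $K$-group with central subgroup $C/\ker\nu=Z$. Let $E$ be the $G$-torsor induced by $z\otimes f\in H^1(K,Z)$.}

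\begin{lem}\label{criterion}
For a field $F\supset K$, the set $E(F)$ is non-empty if and only if
\begin{equation}\label{crit}
z\otimes f\ \in\ \Cores_{K_3\otimes F/F}\,\partial_H\bigl(\ov H(K_3\otimes_KF)\bigr)\ +\ z\otimes\Psi(F).
\end{equation}
\end{lem}

\begin{proof}
The torsor is trivial over $F$ exactly when $z\otimes f$ lies in the image of $(G/Z)(F)\to H^1(F,Z)$. We have $G/Z=\widetilde G/C$, and this map is the composite
$$\ov H(K_3\otimes_KF)\times(J/B)(F)\to H^1(F,C)\xrightarrow{\ \nu\ }H^1(F,Z).$$
On the first factor it is $\Cores\circ\,\partial_H$. Since $H^1(F,J)=1$, the second factor maps onto $H^1(F,B)$. We conclude by Lemma \ref{finite}.
\end{proof}

\begin{theo}\label{triangle}
The torsor $E$ has points over $K_2$, over $K_3$, and over $K_v$ for every $v\in\Omega$. It has no $K$-point.
\end{theo}

\begin{proof}
Over $K_v$, condition \eqref{crit} holds by Proposition \ref{hide} (i). Over $K_2$ it holds because $f$ is a square. For $F=K_3$, Proposition \ref{data} (iv) gives $K_3\otimes_KF=F\times F(\sqrt f)$. By Proposition \ref{norm}, the point $(1,n)$ of $\ov H$ over this algebra shows that \eqref{crit} holds.

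Suppose that \eqref{crit} holds for $F=K$. Extend scalars to $\widehat K$ and apply Proposition \ref{hide} (ii). We obtain $g\in\ov H\bigl(k_3((x))((y))\bigr)$ and $b\in l^\times$ such that
$$z\otimes f=\Cores\,\partial_H(g)+z\otimes\Nm_{l/k}(b)\qquad\text{in }H^1(\widehat K,Z).$$
Write $\partial_H(g)=e+z_1\otimes x+z_2\otimes y$ as in Proposition \ref{local}. Since $[k_3:k]$ is odd, its corestriction is $\Cores_{k_3/k}(e)+z_1\otimes x+z_2\otimes y$. Comparing components in \eqref{dec}, we get $z_1=z_2=1$ and
$$z\otimes f=\Cores_{k_3/k}(e)+\Cores_{l/k}(z\otimes b)\qquad\text{in }H^1(k,Z).$$
Push this equality into $H^1(k,T)$. The first term on the right dies by Proposition \ref{local}. The second dies because $H^1(l,T)=0$. This contradicts Proposition \ref{data} (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $K_0$ be $k((t))(u)$ or $k((X,Y))$. By Examples \ref{examples}, it has a finite extension $K$ to which Theorem \ref{triangle} applies. The Weil restriction $E_0=R_{K/K_0}E$ is a torsor under the connected semisimple group $R_{K/K_0}G$.

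We have $E_0(K_0)=E(K)=\emptyset$. For $m=2,3$ we have $E_0(K_0\otimes_kk_m)=E(K_m)\neq\emptyset$. If $v$ is a discrete valuation of $K_0$, then $K\otimes_{K_0}K_{0,v}$ is the product of the $K_w$ for $w$ above $v$. So $E_0(K_{0,v})=\prod_wE(K_w)$ is not empty.
\end{proof}

\subsection{Consequences for obstructions}

Let $K$, $G$ and $E$ be as in Theorem \ref{main} or Theorem \ref{triangle}. Let $Y$ be a smooth projective compactification of $E$, and $\cX$ any model of $K$ as in \S\ref{setting}.

Recall the obstruction of \cite[\S2.3]{CTPS}. A class $\alpha\in H^r_{nr}(K(Y)/K,\mu_m^{\otimes q})$ is evaluated on a family of points $P_\gamma\in Y(K_\gamma)$, for $\gamma\in\cX^{(1)}$. One then asks whether the residues of the $\alpha(P_\gamma)$ satisfy the reciprocity law at every closed point of $\cX$. We call $\alpha$ \emph{locally constant} if, for every $\gamma$, its restriction to $Y_{K_\gamma}$ comes from $H^r(K_\gamma,\mu_m^{\otimes q})$. These are the analogues of the classes which suffice in Sansuc's theorem.

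\begin{cor}\label{obstruction}
{\rm (i)} Let $\mathcal A$ be a functor from finite extensions of $K$ to abelian groups, with corestriction maps whose composite with restriction is multiplication by the degree. Then every morphism of pointed functors $H^1(-,G)\to\mathcal A$ sends $E$ to zero.

{\rm (ii)} If $\alpha$ is locally constant, then every family $(P_\gamma)$ satisfies the reciprocity law for $\alpha$.
\end{cor}

\begin{proof}
In (i), the image of $E$ is killed by both $2$ and $3$.

For (ii), let $c$ be a zero-cycle of degree one on $Y$. Evaluation and corestriction define a class $\alpha(c)\in H^r(K,\mu_m^{\otimes q})$. Over $K_\gamma$ the class $\alpha$ is constant, so $\alpha(P_\gamma)$ is the image of $\alpha(c)$. The residues of the $\alpha(P_\gamma)$ are thus the residues of a single global class, and these satisfy reciprocity.
\end{proof}

\begin{rema}
The extension $K'/K$ also splits over the fraction field of the complete local ring at each point of the special fibre. So the torsor of Theorem \ref{triangle} is locally trivial in the sense of patching \cite{HHK2} as well.
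\end{rema}

\begin{rema}
Some hypothesis on $k$ is needed. Let $G$ be semisimple with fundamental group $\mu$, and suppose $H^1(K,G^{sc})=1$. Then $H^1(K,G)\to H^2(K,\mu)$ has trivial kernel, so (Z) alone forces $E(K)\neq\emptyset$. This applies in the local case when $k$ is algebraically closed \cite{CTGP}.
\end{rema}

Two points are not settled here. We have not computed the reciprocity obstruction attached to classes which are not locally constant. Our construction also needs $H^1(k,T)\neq0$, so it says nothing about smaller residue fields. This leaves the following question.

\medskip
\emph{If $k$ has cohomological dimension $1$, do {\rm (L)} and {\rm (Z)} together imply that $E$ has a $K$-point?}

\end{document}
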